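\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{Bubble Chains in the Critical Dirichlet Problem on Noncontractible Hyperbolic Domains: All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Omega\Subset\Hh^N$ be a connected $C^2$ domain that is not contractible. We prove that, for every $N\ge4$, the problem
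\[
-\Delta_{\Hh}u=u^{\frac{N+2}{N-2}}\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega
\]
has infinitely many positive solutions, with unbounded energy. Rana, Ruzhansky and Yang obtained one solution when $3\le N\le5$ and $\Omega$ has nontrivial homology modulo two. With their three-dimensional case, our result shows that noncontractibility forces existence in every dimension. The multiplicity theorem also holds for $-\Delta+a$ on Euclidean domains, for any positive $C^1$ potential $a$. The proof combines a reduction that is uniform in the number of bubbles with a linking argument for labelled chains of bubbles along loops.
\end{abstract}

\section{Introduction and main theorem}

Let $N\ge3$ and $p=\frac{N+2}{N-2}$. On a bounded domain $D\subset\R^N$, the solvability of
\[
-\Delta w=w^p,\quad w>0\quad\text{in }D,\qquad w=0\quad\text{on }\partial D
\]
depends on the shape of $D$. Star-shaped domains have no solution \cite{Poh}, while domains with a small hole have one \cite{Coron}. Bahri and Coron \cite{BC} proved existence whenever $H_d(D;\mathbb F_2)\ne0$ for some $d>0$. The difficulty is that Palais--Smale sequences can concentrate into bubbles \cite{Struwe}. A negative potential lowers the energy of a bubble and can restore compactness \cite{BN}. A positive potential raises it.

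We consider, on a connected $C^2$ domain $\Omega\Subset\Hh^N$, the problem
\begin{equation}\label{hyp}
-\Delta_{\Hh}u=\mu u+u^p,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
In the ball model, with $\varphi(x)=2/(1-|x|^2)$, the function $v=\varphi^{(N-2)/2}u$ solves
\begin{equation}\label{euc}
-\Delta v+a(x)v=v^p,\quad v>0\quad\text{in }\Omega,\qquad v=0\quad\text{on }\partial\Omega,
\end{equation}
where $a=(\mu_0-\mu)\varphi^2$ and $\mu_0=N(N-2)/4$. For $N\ge4$, Stapelkamp \cite{Stap} proved existence when $\mu$ lies between $\mu_0$ and the first eigenvalue, and nonexistence on star-shaped domains when $\mu\le\mu_0$. The pure equation $\mu=0$ belongs to the unfavorable range $a>0$.

For that equation, Rana, Ruzhansky and Yang \cite[Theorem~1.1]{RRY} found one solution provided that $N\in\{3,4,5\}$ and $H_d(\Omega;\mathbb F_2)\neq0$ for some $1\le d\le N-1$. They also explain why their estimates stop at $N=6$. A related result in $\R^3$ is due to Aldawood and Ndiaye \cite{AN}.

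The same barrier arose on closed manifolds. Bahri and Brezis \cite{BB} proved existence for every coercive potential in dimensions three to five, and under homological conditions in higher dimensions. Chen and Ma \cite{CM} recently removed these conditions for smooth potentials. Their proof uses mod two cycles of measures supported on curves of bounded length, and it gives one solution. Infinitely many solutions for positive potentials have been constructed under rotational symmetry by Chen, Wei and Yan \cite{CWY} for $N\ge5$ and by V\'etois and Wang \cite{VW} for $N=4$. They place many bubbles on a circle, following Wei and Yan \cite{WY}.

Our main result needs no upper bound on the dimension, no homology and no symmetry.

\begin{theorem}\label{main}
Let $N\ge4$ and $\mu<\mu_0$, and let $\Omega\Subset\Hh^N$ be a connected $C^2$ domain that is not contractible. Then \eqref{hyp} has a sequence of solutions $u_n$ such that
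\[
\int_\Omega u_n^2\,dV_{\Hh}\to0,\qquad \int_\Omega|\nabla_{\Hh}u_n|^2\,dV_{\Hh}\to\infty .
\]
\end{theorem}

\begin{corollary}\label{cor}
For every $N\ge3$, problem \eqref{hyp} with $\mu=0$ has a solution on every noncontractible connected $C^2$ domain $\Omega\Subset\Hh^N$.
\end{corollary}

The case $N=3$ of the corollary is the theorem of \cite{RRY}. Theorem~\ref{main} follows from a Euclidean statement.

\begin{theorem}\label{mainE}
Let $N\ge4$, let $\Omega\subset\R^N$ be a bounded connected $C^2$ domain that is not contractible, and let $a\in C^1(\overline\Omega)$ be positive on $\overline\Omega$. Then \eqref{euc} has solutions $v_n$ with $\|v_n\|_{L^2}\to0$ and $\|\nabla v_n\|_{L^2}\to\infty$.
\end{theorem}

Geodesic balls carry no solution of \eqref{hyp} when $\mu<\mu_0$, so no weaker condition on the homotopy type is possible. The theorems cover domains with only odd torsion in their homology, and acyclic domains with nontrivial fundamental group. We make no claim about multiplicity for $N=3$ or about the endpoint $\mu=\mu_0$.

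The mechanism is as follows. The potential raises the energy of a bubble of concentration $\lambda$ by an amount of order
\[
\varpi(\lambda)=\lambda^{-2}\log\lambda\quad(N=4),\qquad \varpi(\lambda)=\lambda^{-2}\quad(N\ge5).
\]
For $m$ bubbles evenly spaced on a closed curve, the energy in excess of the $m$-bubble level behaves like $m\varpi(\lambda)-m(m/\lambda)^{N-2}$. The maximum over $\lambda$ is positive and tends to zero as $m\to\infty$. This advantage of curves underlies \cite{CWY,VW,CM}, and \cite{CM} also exploits the positive excess of separated configurations.

To detect homotopy rather than homology, we keep the bubbles labelled throughout the deformation and lift their centers to the universal cover. This requires a finite-dimensional reduction that is uniform in $m$, allows towers and clusters near the boundary, and has errors localized to each bubble. It also requires that the deformation stay in the region where the reduction is valid. We achieve this with two vector fields. One is a translation away from the boundary, estimated by a Pohozaev identity in the spirit of \cite{PWY}. The other is a weighted dilation, modelled on Bahri's pseudo-gradients \cite{Bahri}.

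Section~\ref{s2} collects the Green kernel and bubble estimates. Section~\ref{s3} performs the reduction, and Section~\ref{s4} constructs the two vector fields. Section~\ref{s5} builds the test family and proves that it links. Section~\ref{s6} completes the proofs.

\section{Variational setting, Green kernels, and bubble interactions}\label{s2}

Until the last subsection, $N$, $\Omega$ and $a$ are as in Theorem~\ref{mainE}. We write $k=\frac{N-2}2$, $L=-\Delta+a$, $d(x)=\dist(x,\partial\Omega)$ and $\langle f,f'\rangle=\int_{\R^N}ff'$. The outer normal is $\nu$, and functions in $H^1_0(\Omega)$ are extended by zero. Constants $c,C>0$, including those implicit in $O(\cdot)$ and $\asymp$, never depend on the number $m$ of bubbles or on their parameters.

\subsection{The functional and the Green operator}

The solutions of \eqref{euc} are the nonzero critical points of
\[
J(v)=\frac12\int_\Omega(|\nabla v|^2+av^2)-\frac1{p+1}\int_\Omega v_+^{p+1}.
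\]
Let $U(y)=[N(N-2)]^{k/2}(1+|y|^2)^{-k}$, so that $-\Delta U=U^p$, and put $A=\int U^{p+1}$. We use the following form of global compactness \cite{Struwe,CGS}; see \cite[Theorem~3.19]{RRY} for $C^2$ boundaries. The potential plays no role in it, since the sequence tends to zero in $L^2$, and the negative parts tend to zero in $H^1_0$.

\begin{lemma}\label{quant}
Let $(v_n)$ be a Palais--Smale sequence for $J$ with $v_n\rightharpoonup0$. Along a subsequence, $J(v_n)\to lA/N$ for an integer $l\ge0$, and $|v_n|^{p+1}dx$ converges weakly to a measure supported on at most $l$ points of $\overline\Omega$.
\end{lemma}

For $X\in C_c^\infty(\R^N;\R^N)$ and $v\in H^1_0(\Omega)\cap W^{2,2}(\Omega)\cap C^1(\overline\Omega)$, the Pohozaev identity reads
\begin{equation}\label{poh}
-\int_\Omega(Lv-v_+^p)X\cdot\nabla v=\frac12\int_{\partial\Omega}(\partial_\nu v)^2X\cdot\nu+\frac12\int_\Omega\dv(aX)v^2-\mathcal B(v),
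\end{equation}
where
\[
\mathcal B(v)=\int_{\R^N}DX(\nabla v,\nabla v)-\dv X\Big(\frac12|\nabla v|^2-\frac{v_+^{p+1}}{p+1}\Big).
\]
The same computation shows that $\mathcal B$ vanishes on positive solutions of $-\Delta v=v^p$ in $\R^N$.

Let $\Gamma$ be the Newtonian potential and $G$ the Dirichlet Green operator of $L$, whose kernel is extended by zero. By \cite{Zhao,HS},
\begin{equation}\label{green}
G(x,y)\asymp|x-y|^{2-N}\min\Big\{1,\frac{d(x)d(y)}{|x-y|^2}\Big\}\qquad(x,y\in\Omega).
\end{equation}
Hence the Poisson kernel satisfies $\mathcal P(x,y)\asymp d(x)|x-y|^{-N}$. Put $H=\Gamma-G$. Its kernel is symmetric and satisfies $0\le H\le\Gamma$. It is positive semidefinite, by the variational characterizations of $\langle f,Gf\rangle$ and $\langle f,\Gamma f\rangle$. Computing the distributional Laplacian of $Gf$ gives
\begin{equation}\label{tau}
Hf=\Gamma\tau_f,\qquad \tau_f=a\,Gf\,dy-\partial_\nu(Gf)\,dS+f\mathbf 1_{\Omega^c}\,dy,
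\end{equation}
where $dS$ is the surface measure of $\partial\Omega$. All three parts of $\tau_f$ are nonnegative when $f\ge0$.

\subsection{Bubbles and their interactions}

For $\xi=(x_i,\lambda_i)_{i=1}^m$ in $\mathcal M=(\Omega\times(0,\infty))^m$, put $d_i=d(x_i)$ and
\[
U_i(y)=\lambda_i^kU(\lambda_i(y-x_i)),\qquad Q_i=GU_i^p,\qquad V=\sum_iU_i,\qquad W=\sum_iQ_i .
\]
We also write $g_i=-\partial_\nu Q_i\ge0$, $g=\sum g_i$, and $\tau=\tau_f$ for $f=\sum U_i^p$. Thus $V-W=\Gamma\tau$. Define
\begin{gather*}
\eps_{ij}=\langle U_i^p,U_j\rangle,\qquad h_{ij}=\langle U_i^p,HU_j^p\rangle,\qquad h_i=h_{ii},\\
\E=\sum_{i\ne j}\eps_{ij},\qquad I_i=h_i+\sum_{j\ne i}\eps_{ij},\qquad I=\sum_iI_i .
\end{gather*}
Let $\omega_i=(\omega_i^0,\dots,\omega_i^N):\R^N\to S^N$ be the inverse stereographic projection
\[
\omega_i(y)=\frac{\big(1-\lambda_i^2|y-x_i|^2,\ 2\lambda_i(y-x_i)\big)}{1+\lambda_i^2|y-x_i|^2}.
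\]
With $\partial_{i,0}=\lambda_i\partial_{\lambda_i}$ and $\partial_{i,l}=\lambda_i^{-1}\partial_{x_i^l}$, one has $\partial_{i,l}U_i=k\omega_i^lU_i$ for $0\le l\le N$. Finally, set
\[
T_i=k(1+\omega_i^0)U_i\in[0,2kU_i],\qquad t_{ij}=\langle T_i,U_j^p\rangle,\qquad
\zeta_{ij}=\frac{\lambda_i}{\lambda_j}+\frac{\lambda_j}{\lambda_i}+\lambda_i\lambda_j|x_i-x_j|^2 .
\]

\begin{lemma}\label{pair}
Let $i\ne j$.
\begin{enumerate}
\item[\rm(i)] $\eps_{ij}=\Phi(\zeta_{ij})$, where $\Phi(\zeta)\asymp\zeta^{-k}$ and $\zeta\Phi'(\zeta)/\Phi(\zeta)=-k+O(1/\zeta)$ for $\zeta\ge3$.
\item[\rm(ii)] If $\zeta_{ij}\ge3$, then $t_{ij}\le C\zeta_{ij}^{-1}(1+\lambda_j/\lambda_i)\,\eps_{ij}$.
\item[\rm(iii)] For every $\epsilon>0$,
$\displaystyle\int_\Omega U_iU_j+\int_{\partial\Omega}U_iU_j\le\epsilon\,\eps_{ij}+C_\epsilon(\lambda_i\lambda_j)^{-k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The M\"obius group preserves $\eps_{ij}$ and acts on bubbles as it acts on the points $(x_i,1/\lambda_i)$ of the upper half-space. Since $\zeta_{ij}/2$ is the hyperbolic cosine of the distance between two such points, we may assume that $x_i=x_j=0$, $\lambda_i=1$ and $\lambda_j=t\ge1$. Then
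\[
\Phi(t+t^{-1})=t^{-k}\int U(y/t)U(y)^p\,dy .
\]
The integral is comparable to $1$, and its derivative in $\log t$ is $O(1/t)$. This proves (i). Part (ii) follows from (i), because $t_{ij}=k\eps_{ij}+\partial_{i,0}\eps_{ij}$ and $\partial_{i,0}\zeta_{ij}=\zeta_{ij}-2\lambda_j/\lambda_i$.

For (iii), let $\varrho_i(y)=\lambda_i^{-1}+|y-x_i|$. Then $U_i\asymp\lambda_i^{-k}\varrho_i^{2-N}$, and (i) gives $(\lambda_i\lambda_j)^{-k}\max\{\varrho_i,\varrho_j\}^{2-N}\le C\eps_{ij}$. Both measures give mass at most $Ct^{N-1}$ to balls of radius $t\le1$. Hence the region $\min\{\varrho_i,\varrho_j\}<t$ contributes at most $Ct\eps_{ij}$. Its complement contributes at most $C_t(\lambda_i\lambda_j)^{-k}$.
\end{proof}

\begin{lemma}\label{one}
One has $h_i\ge c\min\{1,(\lambda_id_i)^{-N}\}$, and $h_i\ge c\varpi(\lambda_i)$ if $\lambda_i\ge2$. If $\lambda_i\ge2$ and $\lambda_id_i\ge2$, then
\[
g_i(y)\asymp\frac{\lambda_i^{-k}d_i}{|y-x_i|^N},\qquad
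\int_{\partial\Omega}g_i^2\ge c\lambda_i^{2-N}d_i^{1-N},\qquad
h_i\le C\varpi(\lambda_i)+C(\lambda_id_i)^{2-N}.
\]
\end{lemma}

\begin{proof}
By \eqref{tau},
\[
h_i=\int_\Omega aQ_iU_i+\int_{\partial\Omega}g_iU_i+\int_{\Omega^c}U_i^{p+1}.
\]
The last term is comparable to $\min\{1,(\lambda_id_i)^{-N}\}$. The upper bound for $h_i$ follows from $Q_i\le U_i$ and $\int_{\partial\Omega}g_i\le\int U_i^p=C\lambda_i^{-k}$.

Let $a_0=\min a$ and let $\Gamma_0$ be the fundamental solution of $-\Delta+a_0$. Then $H\ge\Gamma-\Gamma_0=a_0\Gamma*\Gamma_0$. For $|x-y|\le1$, this kernel is at least $c|x-y|^{4-N}$ if $N\ge5$, and at least $c\log(2/|x-y|)$ if $N=4$. Integration over $B(x_i,1/\lambda_i)^2$ gives $h_i\ge c\varpi(\lambda_i)$.

Next, $g_i(y)=\int\mathcal P(x,y)U_i(x)^p\,dx$, and the ball $B(x_i,1/\lambda_i)$ gives the lower bound for $g_i$. Let $R=|y-x_i|\ge d_i$. The region $|x-y|\ge R/2$ contributes at most
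\[
CR^{-N}\int(d_i+|x-x_i|)U_i^p\le C\lambda_i^{-k}d_iR^{-N}.
\]
On its complement, $U_i^p\le C\lambda_i^{-k-2}R^{-N-2}$ and $\mathcal P\le C|x-y|^{1-N}$. That region contributes at most $C\lambda_i^{-k-2}R^{-N-1}\le C\lambda_i^{-k}d_iR^{-N}$. The $L^2$ bound follows by integrating over $\partial\Omega\cap B(x_i,2d_i)$.
\end{proof}

\section{A reduction uniform in the multiplicity}\label{s3}

\subsection{Choice of scales and the linear theory}

Put $\beta_0=1+3/N$. Fix $s>N/2$, with conjugate exponent $r=s/(s-1)$, so close to $N/2$ that
\[
0<(p-1)s-r<\beta_0r .
\]
This is possible because $(p-1)s-r=r$ when $s=N/2$. Note that $r<2<s$. Then fix $\kappa=\kappa(N)\in(0,1/4)$ such that, whenever $0<\delta\le m^{-\beta_0}$,
\begin{equation}\label{kappa}
m^{(p-1)s-r}\delta^r\le\delta^{2\kappa s},\qquad (m\delta)^{r-1}\le\delta^\kappa .
\end{equation}
From now on $m$ is large, $o(\cdot)$ refers to $m\to\infty$, and
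\[
\delta=m^{-\beta},\qquad\eta=\delta^\kappa,\qquad
(\beta,\delta_*)=\begin{cases}\big(\frac{N-1}{N-4},\ \delta\big),&N\ge5,\\[2pt]
\big(\max\{20,2/\kappa\},\ \delta/m\big),&N=4.\end{cases}
\]
Thus $\beta\ge\beta_0$ and $\eta\delta=o(\delta_*)$. We work on the open set
\[
\D=\{\xi\in\mathcal M:\ I<6\delta\}.
\]
By Lemmas~\ref{pair} and~\ref{one}, on $\D$ we have
\begin{equation}\label{onD}
\lambda_id_i\ge c\delta^{-1/N},\qquad\sum_i\lambda_i^{-2}\le C\delta,\qquad\zeta_{ij}\ge c\delta^{-1/k}.
\end{equation}

Let $d\sigma_i=U_i^{p+1}dy$ and $P_i\phi=U_i^{-1}\Gamma(U_i^p\phi)$. For a function attached to the index $i$, $\|\cdot\|_t$ denotes the norm of $L^t(\sigma_i)$. The map $\omega_i$ identifies $\sigma_i$ with the uniform measure of mass $A$ on $S^N$. It identifies $P_i$ with the operator whose kernel is a constant multiple of $|\omega-\omega'|^{2-N}$. On spherical harmonics of degree $l$, this operator has the eigenvalue $\frac{k(k+1)}{(k+l)(k+l+1)}$. In particular $P_i1=1$, and the kernel of $1-pP_i$ is spanned by the components of $\omega_i$. By H\"older's inequality and duality,
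\begin{equation}\label{smooth}
\|P_i\phi\|_\infty\le C\|\phi\|_s,\qquad\|U_i^{-1}\Gamma\tau'\|_r\le C\int U_i\,d\tau'\quad\text{for measures }\tau'\ge0 .
\end{equation}
The operator $P_i$ is compact on $L^1$ and on $L^s$. Hence, for $t\in\{1,s\}$, $R\in L^t(\sigma_i)$ and $e\in\R^{N+1}$, the system
\begin{equation}\label{lin}
\phi-pP_i\phi=R+c\cdot\omega_i,\qquad\int\phi\,\omega_i\,d\sigma_i=e
\end{equation}
has a unique solution $(\phi,c)$, and $\|\phi\|_t+|c|\le C(\|R\|_t+|e|)$.

We distribute the nonlinearity among the bubbles. Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Put
\[
\rho_i=\frac{V-U_i}{U_i},\qquad\theta_i=\frac{U_i\,\chi(mU_i/V)}{\sum_jU_j\,\chi(mU_j/V)} .
\]
The denominator is at least $V/2$. Therefore $\sum\theta_i=1$ and
\begin{equation}\label{theta}
\theta_i\le\frac{2}{1+\rho_i}\mathbf 1_{\{1+\rho_i\le4m\}},\qquad 1-\theta_i\le2\rho_i\mathbf 1_{\{\rho_i\ge1/(4m)\}} .
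\end{equation}
Call a function $B$ \emph{$i$-small} if $|B|\le C(1+\rho_i)$ and $\|B\|_r\le CI_i$. For $\psi=(\psi_j)_{j=1}^m$, put $\|\psi\|=\max_j\|\psi_j\|_s$ and
\[
b_i[\psi]=U_i^{-1}\Big(\sum_{j\ne i}G(U_j^p\psi_j)-H(U_i^p\psi_i)\Big).
\]

\begin{lemma}\label{small}
Let $\xi\in\D$. The functions $\rho_i$, $U_i^{-1}H(U_i^p|\psi_i|)/\|\psi\|$ and $b_i[\psi]/\|\psi\|$ are $i$-small. If $B$ is $i$-small, then
\[
\|\theta_i(1+\rho_i)^{p-1}B\|_s\le C\eta^2 .
\]
Moreover, $\|\theta_i(1+\rho_i)^{p-1}\|_s\le C$, $\|1-\theta_i\|_s\le C\eta^2$ and $\|1-\theta_i\|_1\le C\eta I_i$.
\end{lemma}

\begin{proof}
By \eqref{smooth}, $\|\rho_i\|_r\le CI_i$. By \eqref{tau} and \eqref{smooth}, $\|U_i^{-1}Hf\|_r\le C\langle f,HU_i^p\rangle$ for $f\ge0$. Applying this first to $f=U_i^p$ and then to $f=U_i^p|\psi_i|$ gives
\[
\|U_i^{-1}H(U_i^p|\psi_i|)\|_r\le C\|\psi_i\|_s\|U_i^{-1}HU_i^p\|_r\le C\|\psi\|h_i .
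\]
Since $\Gamma(U_j^p|\psi_j|)\le C\|\psi\|U_j$ for every $j$, the first assertion follows. By \eqref{theta},
\[
|\theta_i(1+\rho_i)^{p-1}B|^s\le Cm^{(p-1)s-r}|B|^r,\qquad(1-\theta_i)^s\le C\rho_i^r,\qquad1-\theta_i\le Cm^{r-1}\rho_i^r .
\]
Now integrate and use \eqref{kappa}. For the bound on $\theta_i(1+\rho_i)^{p-1}$, take $B=\rho_i$ on the set $\rho_i\ge1$.
\end{proof}

\subsection{The projected equation}

\begin{proposition}\label{red}
There is a $C^1$ map $\xi\mapsto(u,c_1,\dots,c_m)$ from $\D$ to $H^1_0(\Omega)\times(\R^{N+1})^m$ such that
\begin{equation}\label{proj}
Lu=u_+^p+\sum_iU_i^p\,c_i\cdot\omega_i\quad\text{in }\Omega,\qquad\int uU_i^p\omega_i=0\quad(1\le i\le m).
\end{equation}
More precisely, $u=\sum Gf_i$, where
\[
f_i=U_i^p(1+\phi_i)=\theta_iu_+^p+U_i^p\,c_i\cdot\omega_i .
\]
With $z_i=u/U_i-1$ and $b_i^0=(W-U_i)/U_i$, one has
\begin{gather}
\|\phi_i\|_s\le\eta,\qquad\|\phi_i\|_1+\|z_i\|_r+|c_i|\le CI_i,\label{est1}\\
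\|z_i-P_i\phi_i-b_i^0\|_1+\|\phi_i-pP_i\phi_i-pb_i^0-c_i\cdot\omega_i\|_1\le C\eta I_i .\label{est2}
\end{gather}
\end{proposition}

\begin{proof}
For $\|\phi\|\le\eta$, define $u=\sum G(U_j^p(1+\phi_j))$. Then $z_i=P_i\phi_i+b_i$, where $b_i=b_i[1+\phi]$. The required identities are equivalent to the systems \eqref{lin} with data
\[
R_i(\phi)=\theta_i(1+z_i)_+^p-1-pP_i\phi_i,\qquad e_i(\phi)=-p\int b_i\,\omega_i\,d\sigma_i .
\]
For $0\le t\le1$ let $K_i(t)=p\theta_i(1+tz_i)_+^{p-1}-p$. We have $|z_i|\le C\eta+|b_i|\le C(1+\rho_i)$, and so
\[
|K_i(t)|\le C(1-\theta_i)+C\theta_i(1+\rho_i)^{p-1}(\eta+|b_i|).
\]
Lemma~\ref{small} gives $\|K_i(t)\|_s\le C\eta$. In the same way, $\|R_i(0)\|_s+|e_i(0)|\le C\eta^2$. Furthermore,
\[
DR_i(\phi)\psi=K_i(1)P_i\psi_i+p\theta_i(1+z_i)_+^{p-1}b_i[\psi],
\]
so that $\|DR_i(\phi)\psi\|_s+|De_i\,\psi|\le C\eta\|\psi\|$. Solving \eqref{lin} therefore defines a contraction of the ball $\|\phi\|\le\eta$, whose fixed point is interior.

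As vector spaces, the spaces $L^s(\sigma_i)$ do not depend on $\xi$. The functions $\theta_i$ and $\omega_i$, and the quotient of any two bubbles, are $C^1$ in the parameters with values in $L^\infty(\R^N)$. The implicit function theorem gives the $C^1$ dependence on $\xi$.

For the $L^1$ estimates, write
\[
R_i-pb_i=(\theta_i-1)+z_i\int_0^1K_i(t)\,dt .
\]
By \eqref{smooth}, $\|z_i\|_r\le C\|\phi_i\|_1+CI_i$. Hence $\|R_i-pb_i\|_1\le C\eta(I_i+\|\phi_i\|_1)$. The linear estimate with $t=1$ now gives \eqref{est1}. Finally, $b_i^0=b_i[1]$, so $\|b_i-b_i^0\|_1=\|b_i[\phi]\|_1\le C\eta I_i$. This proves \eqref{est2}.
\end{proof}

The function $u$ is bounded, so it belongs to $W^{2,t}(\Omega)$ for all $t<\infty$. Put $\bar f=\sum|f_i|$. Then $|u|\le G\bar f\le\Gamma\bar f\le CV$. Lemma~\ref{small} and the bound $H\le\Gamma$ give $\sum_j\langle U_j^p,H|f_i|\rangle\le CI_i$. Hence, by \eqref{tau},
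\begin{equation}\label{L2}
\int_\Omega u^2\le C\int V\,d\tau_{\bar f}\le CI .
\end{equation}

\subsection{The reduced energy}

Define the $C^1$ function $F(\xi)=J(u)-mA/N$ on $\D$.

\begin{proposition}\label{exp}
On $\D$,
\begin{align}
2F&=\sum_{i,j}h_{ij}-\E+O(\eta I),\label{F}\\
\partial_{i,l}F&=\frac{kA}{N+1}c_i^l+O(I_i|c_i|),\label{dF}\\
\partial_{i,0}F&=\int(T_i-kU_i)\,d\tau+\sum_{j\ne i}(k\eps_{ij}-t_{ij})+O(\eta I_i).\label{dF0}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{proj}, $\int uLu=\int u_+^{p+1}$. Using \eqref{est1} and \eqref{est2}, we obtain
\[
NJ(u)=\sum_i\int(1+\phi_i)(1+z_i)\,d\sigma_i=mA+\sum_i\int(2\phi_i+b_i^0)\,d\sigma_i+O(\eta I).
\]
Integrating the second expression in \eqref{est2} gives $(1-p)\int\phi_i\,d\sigma_i=p\int b_i^0\,d\sigma_i+O(\eta I_i)$. Since $\frac{2p}{p-1}-1=\frac N2$ and $\sum_i\int b_i^0\,d\sigma_i=\E-\sum h_{ij}$, formula \eqref{F} follows.

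Differentiating $J(u)$ and the constraints in \eqref{proj} yields
\begin{equation}\label{env}
\partial_{i,l}F=-c_i\cdot\int u\,\partial_{i,l}(U_i^p\omega_i).
\end{equation}
Here $u=U_i(1+z_i)$ and $|\partial_{i,l}(U_i^p\omega_i)|\le CU_i^p$. Differentiating $\int U_i\,U_i^p\omega_i=0$ gives
\[
\int U_i\,\partial_{i,l}(U_i^p\omega_i^{l'})=-k\int\omega_i^l\omega_i^{l'}\,d\sigma_i,
\]
which equals $-kA/(N+1)$ if $l=l'$ and $0$ otherwise. This proves \eqref{dF}.

Testing the second expression in \eqref{est2} against $\omega_i^0$ now shows that
\[
\partial_{i,0}F=-\langle kp\,\omega_i^0U_i^p,\,W-U_i\rangle+O(\eta I_i).
\]
Since $W-U_i=\Gamma(\sum_{j\ne i}U_j^p-\tau)$ and $\Gamma(kp\,\omega_i^0U_i^p)=T_i-kU_i$, this is \eqref{dF0}.
\end{proof}

\section{Energy-descent mechanisms at a fixed interaction level}\label{s4}

The next proposition will show that a deformation cannot raise $\E$ from $\delta$ to $2\delta$ without a definite loss of energy. Tangent vectors to $\mathcal M$ are regarded as derivations.

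\begin{proposition}\label{wall}
There is $\epsilon_0>0$ such that the following holds for large $m$. If $\xi\in\D$ satisfies $\delta\le\E\le2\delta$ and $0\le F\le\epsilon_0\delta_*$, then there is a tangent vector $Y$ at $\xi$ such that
\[
Y\lambda_i\le0\quad(1\le i\le m),\qquad YF\le-c\delta_*,\qquad Y\E\le C\frac{\delta}{\delta_*}|YF| .
\]
\end{proposition}

The proof distinguishes two cases, according to the size of the boundary flux $g$.

\subsection{Translation away from the boundary}

Fix $X\in C_c^\infty(\R^N;\R^N)$ with $X\cdot\nu<0$ on $\partial\Omega$, and let $Y_X=\sum_iX(x_i)\cdot\nabla_{x_i}$.

\begin{lemma}\label{bdry}
On $\D$, one has $|Y_X\E|\le C\E$ and
\[
Y_XF\le-c\int_{\partial\Omega}g^2+CI .
\]
\end{lemma}

\begin{proof}
The first bound follows from $|Y_X\zeta_{ij}|\le C\zeta_{ij}$ and Lemma~\ref{pair}(i). By \eqref{env},
\[
Y_XF=\sum_ic_i\cdot\int u\,(X(x_i)\cdot\nabla)(U_i^p\omega_i).
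\]
Replacing $(X(x_i)\cdot\nabla)(U_i^p\omega_i^l)$ by $\dv(U_i^p\omega_i^lX)$ changes it by $O(U_i^p)$. Hence \eqref{est1}, \eqref{proj}, \eqref{poh} and \eqref{L2} give
\[
Y_XF=-\int_\Omega(Lu-u_+^p)X\cdot\nabla u+O(I)=\frac12\int_{\partial\Omega}(\partial_\nu u)^2X\cdot\nu-\mathcal B(u)+O(I).
\]
It remains to prove that $-\partial_\nu u\ge cg$ and that $\mathcal B(u)=O(I)$.

We have $f_i+|c_i|U_i^p\ge0$. Since $\|\phi_i\|_1\le C\delta$, the integral of this function over $B(x_i,1/\lambda_i)$ is at least $c\lambda_i^{-k}$. By Lemma~\ref{one},
\[
-\partial_\nu Gf_i(y)\ge c\lambda_i^{-k}d_i|y-x_i|^{-N}-|c_i|g_i(y)\ge c'g_i(y).
\]
Summing over $i$ proves the first claim.

For the second, write $u=V+\Gamma\tau^*$ with $\tau^*=\sum_i(U_i^p\phi_i\,dy-\tau_{f_i})$. Then $|\tau^*|\le\sum U_i^p|\phi_i|\,dy+\tau_{\bar f}$. Therefore $\Gamma|\tau^*|\le CV$ and
\[
\int V\,d|\tau^*|\le\sum_i\big(\|\phi_i\|_1+\|\phi_i\|_s\|\rho_i\|_r\big)+\int V\,d\tau_{\bar f}\le CI .
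\]
The formula $\int|z-x|^{1-N}|z-y|^{1-N}dz=C|x-y|^{2-N}$ implies
\[
\int|\nabla\Gamma\tau'|\,|\nabla\Gamma\tau''|\le C\int\Gamma|\tau'|\,d|\tau''| .
\]
Thus the gradient part of $\mathcal B(u)$ differs from the sum of the gradient parts of the $\mathcal B(U_i)$ by $O(\E+\int V\,d|\tau^*|)=O(I)$. Also,
\[
u_+^{p+1}=\sum_iU_i^{p+1}(1+\phi_i-c_i\cdot\omega_i)(1+z_i),
\]
which differs from $\sum U_i^{p+1}$ by $O(I)$ in $L^1(\R^N)$. Since $\mathcal B(U_i)=0$, the claim follows.
\end{proof}

Fix $K$ so large that $\int_{\partial\Omega}g^2\ge K\delta$ implies $Y_XF\le-\delta$ on $\D$. In that case Proposition~\ref{wall} holds with $Y=Y_X$. For the rest of the section, $\xi$ satisfies the hypotheses of the proposition and
\begin{equation}\label{caseB}
\int_{\partial\Omega}g^2\le K\delta .
\end{equation}

\subsection{Dominance of the diagonal potential}

Put $\alpha_i=\int aQ_iU_i$ and
\[
\mathcal O=\sum_i\Big(\int U_i\,d\tau-\alpha_i\Big)=\sum_{i,j}h_{ij}-\sum_i\alpha_i .
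\]
Each term in the first sum is nonnegative.

\begin{lemma}\label{diag}
If $N\ge5$, then $\mathcal O=o(\delta)$ and $\sum\alpha_i\ge\delta/2$. If $N=4$, then $\sum\lambda_i^{-2}\ge c\delta/m$.
\end{lemma}

\begin{proof}
Let $M=\sum\lambda_i^{-k}$. By \eqref{tau},
\[
\mathcal O=\sum_{i\ne j}\int_\Omega aU_iQ_j+\int_{\partial\Omega}gV+\sum_i\int_{\Omega^c}(1+\rho_i)\,d\sigma_i .
\]
On $\Omega^c$ we have $U_i^{-1}HU_i^p=1$, so $\sigma_i(\Omega^c)\le CI_i^r$ by Lemma~\ref{small}. By H\"older's inequality, the last sum is $o(\delta)$. Lemma~\ref{one} gives
\[
\int_{\partial\Omega}U_i^2\le C\lambda_i^{2-N}d_i^{3-N}\le\epsilon\int_{\partial\Omega}g_i^2+C_\epsilon\lambda_i^{-2k}.
\]
We combine this with Lemma~\ref{pair}(iii), \eqref{caseB} and the Cauchy--Schwarz inequality. For every $\epsilon>0$ and large $m$, we obtain
\[
\mathcal O\le\epsilon\delta+C_\epsilon M^2 .
\]
On the other hand, \eqref{F} and $F\ge0$ give $\sum\alpha_i+\mathcal O\ge(1-o(1))\delta$.

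If $N\ge5$, then \eqref{onD} gives $M^2\le(\sum\lambda_i^{-3/2})^2\le Cm^{1/2}\delta^{3/2}=o(\delta)$, and the assertion follows. If $N=4$, then $M^2\le m\sum\lambda_i^{-2}$ and
\[
\alpha_i\le C\lambda_i^{-2}\log\lambda_i\le C\lambda_i^{-2}\log m+C\delta^{3/2}.
\]
Taking $\epsilon=1/4$ gives $\delta\le Cm\sum\lambda_i^{-2}$.
\end{proof}

Since $\|1-Q_i/U_i\|_1=h_i=o(1)$, rescaling and dominated convergence give, uniformly in $i$,
\begin{equation}\label{TQ}
\int aT_iQ_i\ge c\lambda_i^{-2},\qquad\text{and}\qquad\int aT_iQ_i=(k-1+o(1))\alpha_i\quad\text{if }N\ge5 .
\end{equation}
The factor $k-1$ comes from $T_i=kU_i+\partial_{i,0}U_i$ and $\partial_{i,0}\int U_i^2=-2\int U_i^2$.

\subsection{The weighted dilation}

A common dilation does not change the interaction between concentric bubbles. We therefore dilate the smaller bubbles faster. Define
\[
\ell(\lambda)=\frac{\log^+(\lambda/\Lambda)}{\log q},\qquad w(\lambda)=\frac{2+\gamma}{\gamma}\big(e^{\gamma\ell(\lambda)}-1\big),
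\]
and write $\ell_i=\ell(\lambda_i)$ and $w_i=w(\lambda_i)$. The parameters, together with an auxiliary scale $\Lambda_1$ and an error $\eta'$, are
\[
\begin{array}{c|ccccc}
&\gamma&\Lambda&q&\Lambda_1&\eta'\\\hline
N=4&1&\delta^{-1}&\delta^{-1/4}&\delta^{-1}&\delta^{1/4}\\
N\ge5&\text{small}&\delta^{-1/2+\gamma}&\delta^{-(1-\gamma)/k}&\delta^{-10}&\delta^{\gamma/k}
\end{array}
\]
In both cases $\eta'\delta=o(\delta_*)$. For $N\ge5$, put $\Lambda_2=\delta^{-1/2}m^{1/2+\gamma}$. Then
\[
\ell(\Lambda_2)=\frac k{1-\gamma}\Big(\gamma+\frac{1+2\gamma}{2\beta}\Big)
\]
does not depend on $m$, and $w(\Lambda_2)\to k/\beta$ as $\gamma\to0$. Our choice of $\beta$ gives $k/\beta<k-1$. We fix $\gamma\in(0,1/4)$ so that
\begin{equation}\label{w2}
w(\Lambda_2)<k-1 .
\end{equation}
In all dimensions, $w\le C$ on $(0,\Lambda_1]$ and $w(\lambda)\le C(\lambda/\Lambda_1)^{1/3}$ for $\lambda\ge\Lambda_1$.

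\begin{proof}[Proof of Proposition~\ref{wall} under \eqref{caseB}]
Take $Y=-\sum_i(1+w_i)\partial_{i,0}$ and put $\E_w=\sum_{i\ne j}w_i\eps_{ij}$. By \eqref{F} and \eqref{dF0},
\begin{equation}\label{virial}
-YF+2kF=S_1+S_2+O\Big(\eta\sum_i(1+w_i)I_i\Big),
\end{equation}
where
\[
S_1=\sum_{i\ne j}\big(kw_i\eps_{ij}-(1+w_i)t_{ij}\big),\qquad
S_2=\sum_i\int\big((1+w_i)T_i-kw_iU_i\big)\,d\tau .
\]

\emph{Step 1: the pair terms.} Consider an unordered pair with $\lambda_i\le\lambda_j$, so that $w_i\le w_j$. By Lemma~\ref{pair}(ii) and \eqref{onD}, $t_{ji}\le C\eta'\eps_{ij}$.

If $\ell_j<\ell_i+1$, then $\lambda_j<q\max\{\lambda_i,\Lambda\}$. By \eqref{onD}, this gives $\lambda_j/\lambda_i\le q$ for $N\ge5$ and $\lambda_j/\lambda_i\le C\delta^{-3/4}$ for $N=4$. Hence also $t_{ij}\le C\eta'\eps_{ij}$.

If $\ell_j\ge\ell_i+1$, we use $t_{ij}\le2k\eps_{ij}$ and
\[
w_j-w_i\ge(2+\gamma)e^{\gamma(\ell_j-1)}\ge2+cw_j .
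\]
In either case, the pair contributes at least $(cw_j-C\eta'(1+w_j))\eps_{ij}$. Consequently
\[
S_1\ge c\E_w-o(\delta_*).
\]

\emph{Step 2: bubbles with $\lambda_i\ge\Lambda_1$.} By \eqref{caseB} and Lemma~\ref{one}, $(\lambda_id_i)^{1-N}\le C\delta/\lambda_i$. Since $\lambda_i\ge1/\delta$, the same lemma gives $h_i\le C(\delta/\lambda_i)^{2/3}$. As $H$ is positive semidefinite,
\[
\int U_i\,d\tau=\sum_jh_{ij}\le h_i^{1/2}\sum_jh_j^{1/2}\le C(m\delta h_i)^{1/2}.
\]
Therefore
\begin{equation}\label{fine}
\sum_{\lambda_i\ge\Lambda_1}w_i\int U_i\,d\tau\le Cm^{3/2}\delta^{1/2}(\delta/\Lambda_1)^{1/3}=o(\delta_*).
\end{equation}
In particular $\sum_iw_ih_i\le C\delta$, and the error in \eqref{virial} is $o(\delta_*+\E_w)$.

\emph{Step 3: the diagonal terms.} If $N=4$, then $w_i=0$ for $\lambda_i<\Lambda_1$. By \eqref{fine}, \eqref{TQ} and Lemma~\ref{diag},
\[
S_2\ge\sum_i\int aT_iQ_i-o(\delta_*)\ge c\delta_* .
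\]
If $N\ge5$, the same three facts give
\[
S_2\ge\sum_{\lambda_i<\Lambda_1}\Big((1+w_i)\int aT_iQ_i-kw_i\alpha_i\Big)-C\mathcal O-o(\delta)
\ge\sum_{\lambda_i<\Lambda_1}(k-1-w_i)\alpha_i-o(\delta).
\]
The bubbles with $\lambda_i>\Lambda_2$ contribute at most $Cm\Lambda_2^{-2}=o(\delta)$ to $\sum\alpha_i$. For the others, \eqref{w2} gives $k-1-w_i\ge c$. Since $\sum\alpha_i\ge\delta/2$, we again have $S_2\ge c\delta_*$.

For $\epsilon_0$ small, \eqref{virial} now yields $-YF\ge c(\delta_*+\E_w)$. Finally, $|\partial_{i,0}\eps_{ij}|\le k\eps_{ij}$, and so
\[
Y\E\le2k(\E+\E_w)\le C\frac\delta{\delta_*}|YF| .\qedhere
\]
\end{proof}

\section{Bubble chains and topological linking}\label{s5}

\subsection{The test family and its energy}

By Whitehead's theorem, there is a least $n\ge1$ with $\pi_n(\Omega)\ne0$. Choose a Lipschitz map $f:[0,1]^n\to\Omega$ that is constant on the boundary and represents a nonzero element of $\pi_n(\Omega)$. As in the Lyusternik--Fet theorem \cite{LF}, we view $f$ as a family of loops $t\mapsto f(t,z)$. Put
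\[
\Pi_m=\{0=t_1\le t_2\le\dots\le t_m\le1\}\times[0,1]^{n-1},
\]
a convex polytope of dimension $m+n-2$. Define
\[
\Xi:\Pi_m\times[1,\infty)\to\mathcal M,\qquad\Xi(t,z,\lambda)=\big(f(t_i,z),\lambda\big)_{i=1}^m .
\]
Over $\partial\Pi_m$, two of the centers coincide.

\begin{lemma}\label{test}
There are numbers $e_m=o(\delta_*)$ with the following property. If $\xi=\Xi(t,z,\lambda)$ satisfies $\E\le\delta$, then $\lambda>m$, $(t,z)\notin\partial\Pi_m$, $\xi\in\D$, and
\[
F(\xi)\le Cm\varpi(\lambda)-c\E,\qquad Cm\varpi(\lambda)\le e_m .
\]
\end{lemma}

\begin{proof}
Coincident centers would give $\E\ge A$. At least $m/2-1$ of the gaps $t_{i+1}-t_i$ are at most $2/m$. Hence $\E\ge cm(1+\lambda/m)^{2-N}$, and $\E\le\delta$ forces
\[
\lambda\ge cm(m/\delta)^{1/(N-2)} .
\]
It follows that $m\varpi(\lambda)\le C\delta m^{-1/(N-2)}$ for $N\ge5$, and $m\varpi(\lambda)\le C\delta m^{-2}\log m$ for $N=4$. Both bounds are $o(\delta_*)$.

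The centers lie in a fixed compact subset of $\Omega$. Thus $h_i\le C\varpi(\lambda)$, and $\xi\in\D$. By \eqref{green}, integration over the balls of radius $1/\lambda$ about $x_i$ and $x_j$ gives
\[
\eps_{ij}-h_{ij}=\langle U_i^p,GU_j^p\rangle\ge c\,\eps_{ij}.
\]
Now apply \eqref{F}.
\end{proof}

\subsection{The chain class}

Let $\widetilde\Omega$ be the universal cover of the compact polyhedron $\overline\Omega$, with deck group $\pi$. Let $D_m\subset\widetilde\Omega^m$ be the union of the subpolyhedra $\{y_i=\sigma y_j\}$, where $i\ne j$ and $\sigma\in\pi$. A lift $\tilde f$ of $f$ defines
\[
\Psi_m:(\Pi_m,\partial\Pi_m)\to(\widetilde\Omega^m,D_m),\qquad\Psi_m(t,z)=\big(\tilde f(t_i,z)\big)_{i=1}^m .
\]

\begin{lemma}\label{class}
For every $m\ge2$, the class $[\Psi_m]\in H_{m+n-2}(\widetilde\Omega^m,D_m;\mathbb Z)$ is nonzero.
\end{lemma}

\begin{proof}
Let $m=2$. If $n=1$, then $\Psi_2$ is a path joining two different components of $D_2$. If $n\ge2$, then $\widetilde\Omega=\overline\Omega$ and $D_2$ is the diagonal. The class $[\Psi_2]$ is the image of an absolute class whose two projections are $0$ and the Hurewicz image of $f$. The latter is nonzero by the Hurewicz theorem, so this absolute class does not come from the diagonal. In both cases $[\Psi_2]\ne0$.

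For $m\ge3$ we use deletion and restriction, as in the theory of arrangements \cite{OT}. Let $\Delta=\{y_{m-1}=y_m\}$, and let $D'$ be the union of all the other subpolyhedra that define $D_m$. Since $\pi$ acts freely, $(\Delta,\Delta\cap D')$ is identified with $(\widetilde\Omega^{m-1},D_{m-1})$. On the facet $t_{m-1}=t_m$, the map $\Psi_m$ is $\Psi_{m-1}$. Every other facet is mapped into $D'$; for example, $y_m\in\pi y_1$ when $t_m=1$. Hence the composition of the connecting homomorphism with excision,
\[
H_{m+n-2}(\widetilde\Omega^m,D_m)\to H_{m+n-3}(D_m,D')\cong H_{m+n-3}(\widetilde\Omega^{m-1},D_{m-1}),
\]
sends $[\Psi_m]$ to $\pm[\Psi_{m-1}]$. The lemma follows by induction.
\end{proof}

\begin{proposition}\label{link}
For each $m\ge2$ there is $r_0>0$ with the following property. Let $1<\Lambda_0<\bar\lambda$ and $\Sigma=\Pi_m\times[1,\bar\lambda]$. Every map $\Xi':\Sigma\to\mathcal M$ that is homotopic to $\Xi|_\Sigma$ relative to $\partial\Sigma$ meets the set
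\[
\mathcal L=\Big\{\xi\in\mathcal M:\ \min_{i\ne j}|x_i-x_j|\ge r_0,\ \ \min_i\lambda_i=\Lambda_0\Big\}.
\]
\end{proposition}

\begin{proof}
The configurations with two equal points form a subpolyhedron of $\overline\Omega^m$. For small $r_0$, a homotopy of $\overline\Omega^m$ starting at the identity preserves this subpolyhedron and moves $\{\min|x_i-x_j|<r_0\}$ into it. Let $\mathcal U\subset\widetilde\Omega^m$ be the preimage of this neighborhood. Lifting the homotopy shows that $H_*(\widetilde\Omega^m,D_m)\to H_*(\widetilde\Omega^m,\mathcal U)$ is injective.

Suppose that $\Xi'$ avoids $\mathcal L$. Its centers lift to a map $\Psi':\Sigma\to\widetilde\Omega^m$ that agrees with $\Psi_m$ on $\partial\Sigma$. The function $\vartheta=\min_i\lambda_i(\Xi')-\Lambda_0$ is negative on $\Pi_m\times\{1\}$ and positive on $\Pi_m\times\{\bar\lambda\}$. Its zero set is mapped by $\Psi'$ into the open set $\mathcal U$.

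Triangulate $\Sigma$ so finely that every simplex meeting $\{\vartheta=0\}$ is mapped into $\mathcal U$, and that $\vartheta>0$ on every simplex meeting $\Pi_m\times\{\bar\lambda\}$. Add the coherently oriented top simplices that meet $\{\vartheta\le0\}$. The boundary of this chain is $\pm\Pi_m\times\{1\}$ plus faces that are mapped into $\mathcal U$. Thus $[\Psi_m]$ vanishes in $H_*(\widetilde\Omega^m,\mathcal U)$, contrary to Lemma~\ref{class}.
\end{proof}

\section{Min-max argument and proof of the main theorem}\label{s6}

\subsection{Solutions with small \texorpdfstring{$L^2$}{L2} norm}

\begin{proposition}\label{exist}
For every large $m$, problem \eqref{euc} has a solution $v$ with $\int_\Omega v^2\le Cm^{-\beta}$.
\end{proposition}

\begin{proof}
Fix a large $m$, and take $r_0$ from Proposition~\ref{link}. On $\mathcal L$ we have $\E\le C_m\Lambda_0^{2-N}$, where $C_m$ may depend on $m$. On $\mathcal L\cap\D$, formula \eqref{F} and Lemma~\ref{one} give
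\[
2F\ge\frac12\sum_ih_i-2\E\ge c\varpi(\Lambda_0)-2C_m\Lambda_0^{2-N}.
\]
Because $N\ge4$, we can choose $\Lambda_0$ large and $b\in(0,e_m)$ so that
\begin{equation}\label{low}
\E<\delta\ \text{ on }\mathcal L,\qquad F>b\ \text{ on }\mathcal L\cap\D .
\end{equation}
Choose $\bar\lambda>\Lambda_0$ so large that the first bound for $F$ in Lemma~\ref{test} is less than $b$ at $\lambda=\bar\lambda$. Let
\[
\mathcal R=\{\xi\in\D:\ b\le F\le e_m,\ \E\le2\delta\}.
\]
By \eqref{F}, $I\le5\delta$ on $\mathcal R$. By \eqref{onD}, every subset of $\mathcal R$ on which the $\lambda_i$ are bounded has compact closure in $\D$. We claim that
\begin{equation}\label{PS}
\inf_{\mathcal R}\ \max_{i,l}|\partial_{i,l}F|=0 .
\end{equation}

Suppose not. At each point of $\mathcal R$ with $\E<\delta$, choose a vector $\pm\partial_{i,l}$ along which $F$ decreases fastest. At each point with $\E\ge\delta$, choose the vector given by Proposition~\ref{wall}. For some $\epsilon>0$ and $\Theta=C\delta/\delta_*$, these vectors satisfy
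\[
YF<-\epsilon,\qquad Y\lambda_i<2\lambda_i,\qquad Y(\E+\Theta F)<0\quad\text{where }\E\ge\delta .
\]
The conditions are open and are convex in $Y$. A partition of unity therefore gives a smooth vector field near $\mathcal R$ that satisfies them.

Consider a trajectory starting at a point of $\mathcal R$ with $\E\le\delta$. As long as $F\ge b$, it satisfies
\[
\E\le\delta+\Theta e_m<2\delta,\qquad\lambda_i(t)\le e^{2t}\lambda_i(0).
\]
It thus stays in a compact part of $\mathcal R$ until it reaches $F=b$, which happens by time $e_m/\epsilon$. The hitting time is continuous, because $YF<0$.

Let $\Sigma_0\subset\Sigma$ be the closed set on which $\E(\Xi)\le\delta$ and $F(\Xi)\ge b$. By Lemma~\ref{test}, $\Sigma_0$ is disjoint from $\partial\Sigma$, and on $\Sigma_0$ we have $F(\Xi)\le e_m$ and $\E(\Xi)<\delta$. In particular, $F(\Xi)=b$ on the frontier of $\Sigma_0$. Flow $\Xi|_{\Sigma_0}$ to the level $b$ and leave $\Xi$ unchanged elsewhere. The resulting map $\Xi'$ is homotopic to $\Xi$ relative to $\partial\Sigma$. At each of its points, either $\E>\delta$, or the point lies in $\D$ and $F\le b$. By \eqref{low}, $\Xi'$ avoids $\mathcal L$. This contradicts Proposition~\ref{link} and proves \eqref{PS}.

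Take a sequence in $\mathcal R$ along which all the $\partial_{i,l}F$ tend to zero. By \eqref{dF}, every $c_i$ tends to zero. By \eqref{proj}, a subsequence of the corresponding functions $u$ is a Palais--Smale sequence for $J$ at a level in $mA/N+[b,e_m]$. It is bounded, and we may assume that it converges weakly to a nonnegative solution $v$ of $Lv=v^p$. The level is not a multiple of $A/N$, so Lemma~\ref{quant} gives $v\not\equiv0$. The strong maximum principle gives $v>0$, and \eqref{L2} gives $\int v^2\le C\delta$.
\end{proof}

\subsection{Growth of the energy}

The last step is a Dirichlet version of the $L^2$-concentration argument for bounded-energy blow-up; compare \cite{DHR}.

\begin{lemma}\label{unb}
If $v_n$ are solutions of \eqref{euc} with $\|v_n\|_{L^2}\to0$, then $\|\nabla v_n\|_{L^2}\to\infty$.
\end{lemma}

\begin{proof}
Otherwise, Lemma~\ref{quant} gives a subsequence and a finite set $\mathcal S\subset\overline\Omega$ such that $v_n^{p-1}\to0$ in $L^{N/2}_{\rm loc}(\overline\Omega\setminus\mathcal S)$. Put $M_n=\int v_n$. The Brezis--Kato argument \cite{BK} and local elliptic estimates show that $v_n=O(M_n)$ in $C^1$ on each compact subset of $\overline\Omega\setminus\mathcal S$. In this proof, constants may depend on the sequence.

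Apply \eqref{poh} with a field $X$ that is constant near each point of $\mathcal S$ and equals $\nu(z)$ near each $z\in\mathcal S\cap\partial\Omega$. Then $\mathcal B(v_n)=O(M_n^2)$, and we obtain
\[
\int_{\partial\Omega}(\partial_\nu v_n)^2\le C\int_\Omega v_n^2+CM_n^2 .
\]
Next take $X(x)=x-z$ near each $z\in\mathcal S$. Then
\[
\mathcal B(v_n)=-k\int_\Omega(|\nabla v_n|^2-v_n^{p+1})+O(M_n^2)=k\int_\Omega av_n^2+O(M_n^2).
\]
Since $N/2-k=1$, identity \eqref{poh} gives
\[
\int_\Omega av_n^2\le C\int_{\partial\Omega}|X|(\partial_\nu v_n)^2+C\int_\Omega|X|v_n^2+CM_n^2 .
\]
As $X$ vanishes on $\mathcal S$, the two estimates imply $\int v_n^2\le CM_n^2$. Along a subsequence, $v_n/M_n\rightharpoonup v_*$ in $L^2(\Omega)$, and $\int v_*=1$.

Let $\psi=G\mathbf 1_\Omega\in C^1(\overline\Omega)$. Let $\chi_t$ be a standard cutoff that vanishes within distance $t$ of $\mathcal S$ and equals $1$ beyond distance $2t$. Testing the equation against $\chi_t\psi/M_n$ and letting $n\to\infty$ gives $\int v_*L(\chi_t\psi)=0$. The function $L(\chi_t\psi)-1$ is $O(t^{-2})$ and is supported on a set of measure $O(t^N)$. Since $N\ge4$, it tends weakly to zero in $L^2$ as $t\to0$. Hence $\int v_*=0$, a contradiction.
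\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorems~\ref{mainE} and~\ref{main}]
Theorem~\ref{mainE} follows from Proposition~\ref{exist} and Lemma~\ref{unb}. For Theorem~\ref{main}, the potential $a=(\mu_0-\mu)\varphi^2$ is smooth and positive on $\overline\Omega$. The substitution $v=\varphi^ku$ transforms \eqref{hyp} into \eqref{euc}, and
\[
\int_\Omega u^2\,dV_{\Hh}=\int_\Omega\varphi^2v^2\,dx,\qquad
\int_\Omega|\nabla_{\Hh}u|^2\,dV_{\Hh}=\int_\Omega\big(|\nabla v|^2+\mu_0\varphi^2v^2\big)\,dx ;
\]
see \cite[Lemma~2.1]{RRY}. Thus Theorem~\ref{mainE} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $N\ge4$, take $\mu=0$ in Theorem~\ref{main}. Let $N=3$, and suppose that $H_1(\Omega;\mathbb F_2)=H_2(\Omega;\mathbb F_2)=0$. By Alexander duality, $\partial\Omega$ is a connected surface of genus zero. By Alexander's theorem, $\Omega$ is then a ball, contrary to the hypothesis. One of the two groups is therefore nonzero, and \cite[Theorem~1.1]{RRY} gives a solution.
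\end{proof}

\end{document}
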